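# Littlewood's conjecture over $\mathbb F_q((1/t))$: the exceptions have dimension zero, but the Cassels–Swinnerton-Dyer conjecture fails

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every finite field $\mathbb F_q$, we prove that the set of exceptions to Littlewood's conjecture over $\mathbb F_q((1/t))$ has Hausdorff dimension zero. We also disprove the function field form of the Cassels–Swinnerton-Dyer–Margulis conjecture on bounded diagonal orbits, for every $q$ and every dimension $n\ge3$. For $n=3$, the bounded orbits form a set of Hausdorff dimension exactly $4$.

## 1. Introduction

Let $R=\mathbb F_q[t]$, $K=\mathbb F_q(t)$, $k=\mathbb F_q((1/t))$ and $\mathcal O=\mathbb F_q[[1/t]]$, with $|t|=q$. Write $\langle\alpha\rangle$ for the distance from $\alpha\in k$ to $R$. Vectors and matrices carry the maximum norm.

Put $G=\mathrm{SL}_n(k)$, $\Gamma=\mathrm{SL}_n(R)$ and $X=G/\Gamma$, and let $A\subset G$ be the diagonal group. We identify $g\Gamma$ with the lattice $gR^n$ of column vectors.

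### The problems and previous results

**Littlewood's conjecture** over $k$ asserts that
$$\inf_{0\ne Q\in R}|Q|\,\langle Q\alpha\rangle\langle Q\beta\rangle=0\qquad\text{for all }\alpha,\beta\in k.$$
Davenport and Lewis [DL] disproved it for infinite constant fields. For finite fields it is open; see [Ho].

Over $\mathbb R$, Einsiedler, Katok and Lindenstrauss [EKL] proved that the exceptions have Hausdorff dimension zero. Einsiedler, Lindenstrauss and Mohammadi [ELM] proved a version of the underlying measure classification over $k$. As Adiceam and Badziahin record [AB, §1.1], that classification left open whether the exceptions over $k$ have dimension zero. Exceptional pairs consist of badly approximable series, so they form a null set. I know of no earlier bound on their dimension below the trivial bound $2$.

**The conjecture of Cassels and Swinnerton-Dyer** [CS] for $n=3$, and of Margulis [Ma] for $n\ge3$, states over $\mathbb R$ that bounded $A$-orbits are closed.

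Over $k$, Huang and Shi [HS] found a counterexample for $n=4$ in characteristics $3,5,7,11$. They use counterexamples to the $t$-adic Littlewood conjecture, first found in [ANL] and now known in every odd characteristic [LS]. Their construction is specific to $n=4$. I know of no earlier counterexample for $n=3$, or in characteristic $2$.

### Results

The following theorems hold for every prime power $q$.

**Theorem 1.** *For every $\delta>0$, the set*
$$E_\delta=\{(\alpha,\beta)\in\mathcal O^2:\ |Q|\langle Q\alpha\rangle\langle Q\beta\rangle\ge\delta\text{ for all }0\ne Q\in R\}$$
*has upper box dimension zero. Hence the exceptions to Littlewood's conjecture over $k$ have Hausdorff dimension zero.*

**Theorem 2.** *For every $n\ge3$, the space $X$ contains a compact $A$-invariant set of Hausdorff dimension at least $2(n-1)$. There are uncountably many bounded $A$-orbits that are not closed. There are products $F$ of $n$ independent linear forms over $k$, not proportional to any form over $K$, with $\inf_{0\ne x\in R^n}|F(x)|>0$.*

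**Theorem 3.** *For $n=3$, the set of points with bounded $A$-orbit has Hausdorff dimension exactly $4$.*

Over $\mathbb R$, the corresponding dimension is $2$ by [EKL]. We do not decide Littlewood's conjecture itself.

### Method

The starting point is an idea used by Selemenchuk [Se, Theorem 4.7 and Lemma 4.9] to study gap probabilities. Elementary modifications of a bundle on $\mathbb P^1$ along eigenlines carry a difference connection with them, and stability of the connection bounds the splitting type of the bundle.

A lattice is a bundle on $\mathbb P^1$, and $A$ acts by modifications at infinity. A suitable connection without invariant subbundles should therefore force a bounded orbit. Division algebras over $\mathbb F_q(t^n)$ supply such structures, and this gives Theorem 2. The examples are compact twists of the subfield orbits noted in [ELM, §1.1].

These examples also block the proof of [EKL], which rests on the absence of compactly supported measures of positive entropy. To prove Theorem 1, we show that all such measures live on countably many sets defined by subfields. We then show that the limit measure produced by Littlewood exceptions gives no mass to these sets.

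We use Mahler's criterion throughout. The set $X(\delta)$ of lattices with no nonzero vector of norm less than $\delta$ is compact, and every compact set lies in some $X(\delta)$. Thus $Ax$ is bounded if and only if $\inf_{0\ne v\in x}|v_1\cdots v_n|>0$.

## 2. Proof of Theorem 2

Put $s=t^n$, $K_0=\mathbb F_q(s)$ and $k_0=\mathbb F_q((1/s))$. Then $k=K\otimes_{K_0}k_0$.

**Lemma 2.1.** *There is a central division algebra $D$ of degree $n$ over $K_0$ that contains $K$ and is split by $k_0$.*

*Proof.* We find two finite places of $K_0$ at which $K/K_0$ has local degree $n$. One is $s=0$.

For the other, write $n=p^en'$, where $p$ is the characteristic and $p\nmid n'$. Choose a power $q'$ of $q$ with $n'\mid q'-1$, and a generator $\gamma$ of $\mathbb F_{q'}^\times$. The polynomial $T^{n'}-\gamma$ is irreducible over $\mathbb F_{q'}$ [LN, Theorem 3.75]. So the place of $K_0$ defined by $\gamma$ is inert in $\mathbb F_q(t^{p^e})$. It has a unique extension to the purely inseparable extension $K$, and its local degree is $n$.

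By the Albert–Brauer–Hasse–Noether theorem [Re, §32], there is a division algebra of degree $n$ with invariants $1/n$ and $-1/n$ at these two places and $0$ elsewhere. It is split by $k_0$ and by $K$. Since $[K:K_0]=n$, it contains $K$. ∎

The simple module of $D\otimes k_0\cong M_n(k_0)$ is one-dimensional over the subfield $k$. We may therefore identify
$$D\otimes_{K_0}k_0=\operatorname{End}_{k_0}(k),$$
with $k$ acting by multiplication. A left $K$-basis $D_1,\dots,D_n$ of $D$ is a left $k$-basis of this algebra. For $\xi\in k$, define the linear form
$$f_\xi(x)=\sum_jx_jD_j(\xi),\qquad x\in k^n.$$
Let $\xi_1,\dots,\xi_n$ be any $k_0$-basis of $k$. The forms $f_{\xi_i}$ are independent, because a common zero $x$ gives the zero endomorphism $\sum x_jD_j$.

Let $\Delta(\eta_1,\dots,\eta_n)$ be the determinant of the coordinates of the $\eta_i\in k$ in the $k_0$-basis $1,t,\dots,t^{n-1}$. The coordinates of $\eta$ have absolute value at most $|\eta|$, so $|\Delta|\le\prod|\eta_i|$.

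For $0\ne x\in R^n$, the element $y=\sum x_jD_j$ is nonzero and lies in a fixed finitely generated $\mathbb F_q[s]$-submodule of $D$. Its reduced norm is thus a nonzero element of $K_0$ with a fixed denominator. Hence $|\operatorname{Nrd}y|\ge c$ for a constant $c>0$. Since $\operatorname{Nrd}y=\det_{k_0}y$, we get
$$\prod_i|f_{\xi_i}(x)|\ \ge\ |\Delta(y\xi_1,\dots,y\xi_n)|\ \ge\ c\,|\Delta(\xi_1,\dots,\xi_n)|.\tag{2.1}$$

Let $g_0$ have rows $f_1,f_t,\dots,f_{t^{n-1}}$, and choose a diagonal matrix $m$ with $\det(mg_0)=1$. By (2.1), the $A$-invariant set
$$A\,m\,\mathrm{SL}_n(k_0)\,g_0\Gamma/\Gamma$$
is relatively compact. The field $k_0$ has Hausdorff dimension $1/n$ in $k$. Gauss decomposition gives locally bi-Lipschitz coordinates, so this set has dimension at least
$$(n-1)+\frac{n(n-1)}n=2(n-1).$$

Only countably many orbits $Ag\Gamma$ are compact, because for such an orbit the rows of $g$ are eigenvectors of an element of $\Gamma$ with distinct eigenvalues. By unique factorization, only countably many orbits come from products proportional to a form over $K$. Each orbit has dimension at most $n-1$, so Theorem 2 follows. ∎

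**Example.** Suppose $n\mid q-1$. Let $\gamma$ generate $\mathbb F_q^\times$, let $\zeta\in\mathbb F_q^\times$ have order $n$, and put $\theta=(1-\gamma t^{-n})^{1/n}\in k_0$. The operator $S\xi(t)=\theta\,\xi(\zeta t)$ generates a cyclic algebra together with $K$. This is a division algebra, because $S^n$ is a uniformizer at the inert place $s=\gamma$. The forms are
$$f_\xi(x)=\sum_{j=0}^{n-1}\theta^j\,\xi(\zeta^jt)\,x_j.$$
Left multiplication by $S$ is the difference connection mentioned in the introduction.

## 3. Compactly supported measures of positive entropy

From now on $G=\mathrm{SL}_3(k)$. Let $e_1,e_2,e_3$ be the standard **rows**, and $E_{ij}$ the matrix units. A *subfield* means an infinite closed subfield $k'\subset k$. Such a field has finite index in $k$.

A *$k'$-form* is a set of rows $V=k'^3g$ with $g\in\mathrm{GL}_3(k)$. Put
$$\widehat V=\{\lambda v:\lambda\in k,\ v\in V\},\qquad \mathrm{SL}(V)=g^{-1}\mathrm{SL}_3(k')g.$$
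The cone $\widehat V$ is closed. Let $\mathcal G(V)$ be the set of matrices in $G$ whose rows lie in $\widehat V$. Then $\mathcal G(V)=Ag_1\mathrm{SL}(V)$ for any $g_1\in\mathcal G(V)$.

Suppose that $\Lambda_V=\Gamma\cap\mathrm{SL}(V)$ is cocompact in $\mathrm{SL}(V)$. Since $A\cap\mathrm{SL}_3(k')$ is cocompact in $A$, we have
$$\mathcal G(V)=C\Lambda_V\quad\text{for a compact set }C.\tag{3.1}$$
In this case we call the compact $A$-invariant set $\mathcal G(V)\Gamma/\Gamma$ a *special set*, with field $k'$.

We use the following theorem, valid in every characteristic.

**Theorem** ([ELM, Theorem 1.1]). *Let $\mu$ be an $A$-invariant ergodic probability measure on $X$ with $h_\mu(d)>0$ for some $d\in A$. Then there are a closed subgroup $\Sigma\subset G$, with $A_0=A\cap\Sigma$ cocompact in $A$, and a $\Sigma$-invariant probability measure $\mu_0$ on a closed orbit $\Sigma x$, such that $\mu$ is the average of the translates of $\mu_0$ over $A/A_0$.*

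**Proposition 3.1.** *There are only countably many special sets. If the measure $\mu$ above has compact support, then it is supported on a special set.*

*Proof.* The group $\Lambda_V$ is a cocompact lattice in a compactly generated group, so it is finitely generated. The lines in $\widehat V$ are exactly the row spaces of the rank one limits of scalar multiples of elements of $\mathrm{SL}(V)$. By cocompactness, the same holds with $\Lambda_V$ in place of $\mathrm{SL}(V)$. So $\Lambda_V$ determines $\mathcal G(V)$, and countability follows.

Now let $\mu$ have compact support. Then $\Sigma x$ is compact and $Ax$ is bounded. The stabilizer $\Lambda$ of $x$ in $\Sigma$ is cocompact. For $i\ne j$, put
$$S_{ij}=\{s\in k:1+sE_{ij}\in\Sigma\}.$$
This closed additive group is stable under multiplication by $d_i/d_j$ for $d\in A_0$. It is therefore a vector space over some subfield.

We use the following observation.

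$(*)$ *Suppose elements of $\Sigma$ tend to $1$, their $(i,j)$ entries have absolute value $\varepsilon>0$, and their other off-diagonal entries are $O(\varepsilon)$. Then $S_{ij}\ne0$.*

Indeed, conjugate by $d\in A_0$ with $|d_i|\asymp\varepsilon^{-1/2}$ and $|d_j|\asymp\varepsilon^{1/2}$. A subsequence converges to $1+sE_{ij}$ with $s\ne0$.

*Step 1: some $S_{ij}$ is nonzero.* Otherwise $(*)$ shows that $A_0$ is open in $\Sigma$. Then $\Sigma x$ is a finite union of compact $A_0$-orbits, and $\mu$ has zero entropy.

*Step 2: all $S_{lm}$ are nonzero.* Suppose $S_{ij}\ne0$ and $S_{lm}=0$. For $\sigma\in\Sigma$, apply $(*)$ to $1+s\sigma E_{ij}\sigma^{-1}$, with $s\to0$ in $S_{ij}$. This gives
$$\sigma_{li}(\sigma^{-1})_{jm}=0\qquad(\sigma\in\Sigma).$$
One factor vanishes identically on the identity component of the Zariski closure of $\Sigma$. So a closed subgroup $\Sigma'$ of finite index in $\Sigma$ acts reducibly on $k^3$.

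As $\Sigma'\cap A$ is cocompact in $A$, the invariant subspaces are coordinate subspaces. After applying inverse transpose if necessary, $\Sigma'$ preserves a coordinate plane. It therefore multiplies one coordinate by a character.

That coordinate is injective on the lattice $x$, because $Ax$ is bounded. So the character is injective on $\Lambda'=\Lambda\cap\Sigma'$, and $\Lambda'$ is abelian. By cocompactness, each element of $\Lambda'$ has a bounded conjugacy class in $\Sigma'$. Conjugation by $\Sigma'\cap A$ shows that it is diagonal. Thus $\Sigma'\subset CA$ for a compact set $C$. This is impossible, because $\Sigma'$ contains $1+sE_{ij}$ for arbitrarily large $s$.

*Step 3: the field.* Commutators give $S_{ij}S_{jl}\subset S_{il}$ for distinct $i,j,l$. After conjugating by a diagonal matrix, assume $1\in S_{12}\cap S_{23}$. Put $S=S_{13}$, which then contains $S_{12}$ and $S_{23}$. The ring $k'=\{s:sS\subset S\}$ contains a subfield, so it is itself a subfield.

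For nonzero $s\in S_{32}$ we have $sS\subset S_{12}\subset S$. Hence $s\in k'$ and $S_{12}=S$. In the same way, $S_{21}\subset k'$ and $S_{23}=S$. Now $SS\subset S$ and $1\in S$, so $S=k'$. The inclusions
$$S_{31}S_{12}\subset S_{32},\qquad S_{23}S_{31}\subset S_{21},\qquad S_{32}S_{21}\subset S_{31}$$
show that every $S_{ij}$ equals $k'$. Thus $H=\mathrm{SL}_3(k')\subset\Sigma$.

*Step 4: the group.* Let $\sigma\in\Sigma$ and $N=\sigma E_{ij}\sigma^{-1}$, with $i\ne j$. For $l\ne m$ and $y\in k'^\times$, conjugate $1+y^2N\in\Sigma$ by the diagonal element of $H$ with entries $y^{-1},y$ in positions $l,m$. Letting $y\to0$ gives $N_{lm}\in k'$.

This applies also to every $H$-conjugate of $N$. Since $N$ has rank one and $H$ is Zariski dense, some conjugate has no zero entries. Its diagonal entries also lie in $k'$, by identities such as $N_{11}=N_{12}N_{31}/N_{32}$. Hence $N\in M_3(k')$.

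So $\sigma$ normalizes $M_3(k')$, and $\sigma\in k^\times\mathrm{GL}_3(k')$ by the Skolem–Noether theorem. It follows that $\Sigma=A_0H$ is compactly generated, and that $\Sigma/H$ is abelian of exponent dividing $3$. The finitely generated group $\Lambda$ has finite image in $\Sigma/H$, so $\Lambda\cap H$ is cocompact in $H$. Undoing the diagonal conjugation, we see that $A\Sigma x$ is a special set. ∎

**Corollary 3.2.** *Let $\nu$ be a compactly supported probability measure invariant under a closed cocompact subgroup $A'\subset A$. If every special set is $\nu$-null, then $h_\nu(d)=0$ for all $d\in A'$.*

*Proof.* Average $\nu$ over $A/A'$. This preserves the entropy of $d$, and special sets remain null. By Proposition 3.1, almost every $A$-ergodic component of the average has zero entropy. ∎

## 4. Four lemmas

Call a $k'$-form $V$ *diagonal* if $e_1,e_2,e_3\in\widehat V$. Call it *reduced* if some matrix in $\mathrm{GL}_3(\mathcal O)$ has all its rows in $\widehat V$. Diagonal forms are reduced, and right multiplication by $\mathrm{GL}_3(\mathcal O)$ preserves reducedness. For $d\in A$,
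$$\text{if $w$ has rows in $\widehat V$ and $dwd^{-1}\in\mathrm{GL}_3(\mathcal O)$, then $Vd^{-1}$ is reduced.}\tag{4.1}$$

Given a special set $Y=\mathcal G(V_0)\Gamma/\Gamma$, put
$$\mathcal M(g\Gamma)=\{V_0\gamma g^{-1}:\gamma\in\Gamma\}.$$
Then $\mathcal M(gx)=\mathcal M(x)g^{-1}$. A point $x$ lies in $Y$ exactly when $\mathcal M(x)$ has a diagonal member.

**Lemma 4.1.** *There are constants $N_0,c_0$, depending on $Y$, such that every $\mathcal M(x)$ has at most $N_0$ reduced members, and has none unless $x\in X(q^{-c_0})$.*

*Proof.* By (3.1), $\mathrm{SL}_3(\mathcal O)\mathcal G(V_0)=C\Lambda_{V_0}$ with $C$ compact. If $V_0\gamma g^{-1}$ is reduced, we can change $\gamma$ within $\Lambda_{V_0}\gamma$ so that $g\gamma^{-1}\in C$. Thus $g\Gamma$ lies in a fixed compact set, and there are at most $|C^{-1}C\cap\Gamma|$ choices of $\gamma$. ∎

**Lemma 4.2.** *Let $d\in A$.*

*(a) If $V$ and $Vd^{-1}$ are reduced, then some $w\in\mathrm{GL}_3(\mathcal O)$ with rows in $\widehat V$ satisfies $w_{jj}=1$ and $|w_{jl}|\le|d_l/d_j|$ for all $j,l$.*

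*(b) Suppose the $|d_j|$ are distinct, and $Vd^m$ and $Vd^{-m}$ are reduced for some $m\ge1$. Then some matrix within $q^{-m}$ of the identity has its rows in $\widehat V$.*

*Proof.* (a) The two $k'$-norms $\|v\|$ and $\|vd^{-1}\|$ on $V$ have a common orthogonal basis $v_1,v_2,v_3$ [We, Ch. II, §1]. By Hadamard's inequality, an orthogonal basis minimizes the product of the norms divided by $|\det|$ among all $k'$-bases. Reducedness therefore gives
$$\prod\|v_j\|=\prod\|v_jd^{-1}\|=|\det(v_1,v_2,v_3)|.$$
Order the basis so that the right side is at most $\prod|v_{jj}|$. Then $\|v_j\|=|v_{jj}|$ and $\|v_jd^{-1}\|=|v_{jj}/d_j|$. Take the rows $v_j/v_{jj}$.

(b) Apply (a) to $Vd^m$ and $d^{2m}$, and take $d^mwd^{-m}$. ∎

**Lemma 4.3.** *Let $V$ be reduced and $i\ne1$. Let $s_0=0,s_1,s_2\in\mathcal O$ have mutual distances at least $\eta>0$, with $s_2/s_1\in k'$. If each $p_m=e_i+s_me_1$ is within $\varepsilon$ of $\widehat V$, then $e_1$ is within $O(\varepsilon\eta^{-4})$ of $\widehat V$. The constant depends only on $k'$.*

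*Proof.* We may assume that $\varepsilon\eta^{-4}$ is small. As $V$ is reduced, we can write $V=k'^3g$ with $\|g^{\pm1}\|=O(1)$. Choose $v_m\in V$ and $\lambda_m\in k$ with $|\lambda_m|\asymp1$ and $\lambda_mp_m=v_m+O(\varepsilon)$.

Put $\rho=s_2/s_1$. Both $|\rho|$ and $|1-\rho|$ lie in $[\eta,\eta^{-1}]$, and $p_2=(1-\rho)p_0+\rho p_1$. Hence
$$v_2=(1-\rho)\frac{\lambda_2}{\lambda_0}v_0+\rho\frac{\lambda_2}{\lambda_1}v_1+O(\varepsilon\eta^{-1}).$$
The rows $v_mg^{-1}$ have entries in $k'$, and $\|v_0\wedge v_1\|\gg\eta$. By Cramer's rule, both coefficients are within $O(\varepsilon\eta^{-2})$ of $k'$.

Since $\rho\in k'$, the ratios $\lambda_2/\lambda_0$ and $\lambda_2/\lambda_1$ are within $O(\varepsilon\eta^{-3})$ of $k'$. So $\lambda_2p_0$, $\lambda_2p_1$ and their difference $\lambda_2s_1e_1$ are within $O(\varepsilon\eta^{-3})$ of $V$. Divide by $\lambda_2s_1$. ∎

The last lemma is an ultrametric version of a standard fact [LY]. Put
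$$a=\operatorname{diag}(t^{-1},t,1).$$
For $i=1,2,3$, let $a_i\in A$ have entry $t^2$ in position $i$ and $t^{-1}$ elsewhere. Let $G_j=\{g\in G:\|g-1\|\le q^{-j}\}$.

Fix a Mahler compact set $Z=X(\delta_0)$. Choose $r\ge4$ so that $q^{-r}<\delta_0$ and $G_{r-3}$ acts freely on $Z$. For $j\ge r$, let $\mathcal P_j$ be the finite clopen partition of $Z$ into $G_j$-orbits. For $d\in\{a,a_1,a_2,a_3\}$, freeness gives:
$$\text{if $g\in G_r$ and $x,gx$ have the same $\mathcal P_r$-itinerary under $d$ up to time $m$, then $d^mgd^{-m}\in G_r$.}\tag{4.2}$$

**Lemma 4.4.** *Let $d$ be one of these four elements, and $\nu$ a $d$-invariant probability measure on $Z$. Let $W$ be the unipotent group expanded by $d$, and $\xi_j$ the partition into orbits of $W_j=W\cap G_j$. Then*
$$h_\nu(d,\mathcal P_j)=H_\nu(d^{-1}\xi_j\mid\xi_j).$$
*In particular, $h_\nu(d)=0$ if and only if almost all conditional measures on $\xi_r$ are point masses. For $d=a_i$, we have $h_\nu(d)=h_\nu(d,\mathcal P_r)$.*

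*Proof.* For $l\ge j$, let $\mathcal Q_l$ be the finite partition into orbits of $G_lW_j$. Let $M$ be the centralizer of $d$. By freeness and Gauss decomposition, the past $\eta_l=\bigvee_{m\ge0}d^m\mathcal Q_l$ is the partition into orbits of $(M\cap G_l)W_j$, modulo null sets. On its atoms, $d^{-1}\mathcal Q_l$ and $d^{-1}\mathcal P_j$ agree. Hence
$$h_\nu(d,\mathcal Q_l)=H_\nu(d^{-1}\mathcal P_j\mid\eta_l).$$
The left side is nondecreasing in $l$ and the right side is nonincreasing, so both are constant. Since $\mathcal Q_j=\mathcal P_j$ and $\eta_l\uparrow\xi_j$, the formula follows.

The conditional entropy vanishes exactly when $\xi_j=d^{-m}\xi_j$ modulo $\nu$ for all $m\ge0$. This means that the conditional measures are point masses. Finally, $h_\nu(d)=\lim_jh_\nu(d,\mathcal P_j)$, and $\xi_{j+3}=d^{-1}\xi_j$ when $d=a_i$. ∎

## 5. Proof of Theorem 1

Suppose that $E_\delta$ has positive upper box dimension, where $\delta\le1$. Take $Z=X(\delta^{1/3})$ and $r$ as above. We construct a measure $\nu$, show that it gives positive mass to a special set, and then show that this mass is zero.

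### 5.1. A measure of positive entropy

We begin as in [EKL]. Put
$$u(\alpha,\beta)=1+\alpha E_{21}+\beta E_{31},\qquad d_{m,n}=\operatorname{diag}(t^{-m-n},t^m,t^n),\qquad \mathbf e=(0,0,1)^T.$$
Let $\Omega^+$ be the compact set of lattices $x$ such that $\mathbf e\in x$ and $d_{m,n}x\in Z$ for all $m,n\ge0$. It is mapped into itself by $a=d_{1,0}$.

If $(\alpha,\beta)\in E_\delta$, then $u(\alpha,\beta)\Gamma\in\Omega^+$. Indeed, consider a nonzero vector of $d_{m,n}u(\alpha,\beta)R^3$. If its first coordinate is nonzero, the product of its coordinates has absolute value at least $\delta$. Otherwise its norm is at least $1$.

By (4.2), two pairs in one ball of radius $q^{-r}$ are within $q^{-m}$ of each other if their lattices have the same itinerary up to time $m$. So $a$ has positive topological entropy on $\Omega^+$. The variational principle gives an ergodic $a$-invariant measure $\mu$ of positive entropy on
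$$\Omega=\bigcap_{m\ge0}a^m\Omega^+=\{x:\ \mathbf e\in x,\ \ d_{m,n}x\in Z\text{ for all }m\in\mathbb Z,\ n\ge0\}.$$

Let $W_r$ be as in Lemma 4.4 for $d=a$. If $w\in W_r$ and $x,wx\in\Omega$, then $w\mathbf e-\mathbf e$ is a vector of $wx$ of norm at most $q^{-r}$, so it is zero. Thus $w$ belongs to
$$U_r=\{u(\alpha,\beta):|\alpha|,|\beta|\le q^{-r}\}.$$
Call the intersections of $\Omega$ with $U_r$-orbits *plaques*, and let $\xi$ be the partition into plaques. The coordinates $\alpha,\beta$ are defined on each plaque up to additive constants.

By Lemma 4.4, the conditional measures of $\mu$ on plaques are not almost all point masses. We say that **Case II** holds if $\beta$ is almost surely constant on almost every plaque, and that **Case I** holds otherwise. Define:

| | $\varphi$ | $i$ | $c$ | $b$ | $\omega$ |
|---|---|---|---|---|---|
| Case I | $\beta$ | $3$ | $\operatorname{diag}(t,t^{-2},t)$ | $\operatorname{diag}(t^{-1},1,t)=a^2c$ | $1$ |
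| Case II | $\alpha$ | $2$ | $\operatorname{diag}(t^{-1},t^{-1},t^2)$ | $a$ | $2$ |

In both cases, $\varphi$ has a nontrivial conditional distribution on a set of plaques of positive measure. Also $\varphi(aua^{-1})=t^\omega\varphi(u)$, and $c^n\Omega\subset Z$ for $n\ge0$.

If two points in the support of a typical conditional measure differ by $u=u(\alpha,\beta)$, then
$$c^nuc^{-n}=\begin{cases}u(t^{-3n}\alpha,\beta)&\text{in Case I},\\ u(\alpha,0)&\text{in Case II}.\end{cases}\tag{5.1}$$

### 5.2. Small balls have small measure

**Lemma 5.1.** *There are an integer $\ell\ge1$ and a bounded function $f\ge0$ on $\Omega$, with $\int f\,d\mu>0$, that have the following property. Put $F_j=\sum_{m=0}^{j-1}f\circ a^m$. On almost every plaque, for every ball $J\subset k$ of radius $q^{-r-2(j+\ell)}$ and every $T>0$, the conditional probability satisfies*
$$\mathbb P(\varphi\in J,\ F_j\ge T)\le\ell e^{-T/\ell}.$$
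*In particular, the conditional distribution of $\varphi$ almost surely has no atoms.*

*Proof.* Let $e^{-f(x)}$ be the largest conditional probability, on the plaque of $x$, that $\varphi$ lies in a given ball of radius $q^{-r-\omega\ell}$. Then $f$ is bounded, and $\int f\,d\mu>0$ if $\ell$ is large enough.

Fix a typical plaque. For $0\le m\le j+\ell$, let $J_m\supset J$ be the ball of radius $q^{-r-\omega m}$. The event $\varphi\in J_m$ is measurable with respect to $a^{-m}\xi$, and these partitions increase with $m$. Invariance of $\mu$ gives, for $m<j$,
$$\mathbb P(\varphi\in J_{m+\ell}\mid a^{-m}\xi)\le\mathbf 1_{\varphi\in J_m}\,e^{-f\circ a^m}.$$
Iterating along a residue class $m_0$ modulo $\ell$ gives
$$\mathbb E\Big[\mathbf 1_{\varphi\in J}\exp\sum_{0\le m<j,\ m\equiv m_0}f\circ a^m\Big]\le1.$$
If $F_j\ge T$, one of these $\ell$ sums is at least $T/\ell$. Markov's inequality proves the bound. There are no atoms because $F_j\to\infty$ almost surely. ∎

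### 5.3. The limit measure gives mass to a special set

Sample $x$ from $\mu$. Sample $u_1x$ and $u_2x$ independently from the conditional measure on its plaque, and put $s_m=\varphi(u_m)$. By Lemma 5.1, $s_1\ne0$ almost surely.

Independently, choose $n$ uniformly in $\{0,\dots,N-1\}$ and put $z=c^nx$. Pass to a weak limit of the laws of $(x,s_1,s_2,z)$ along a sequence $N\to\infty$. Let $\nu$ be the limiting law of $z$. The limit has three properties.

1. The law of $(x,z)$ is invariant under $a\times a$. The measure $\nu$ is invariant under the cocompact subgroup $\langle a,c\rangle$ of $A$.
2. The points $z_m=(1+s_mE_{i1})z$ have law $\nu$. This follows from (5.1), because $u_mx$ has law $\mu$.
3. The pair $(s_1,s_2)$ and the point $z$ are conditionally independent given $x$.

Property 3 holds for each $N$. It passes to the limit because the law of $(x,s_1,s_2)$ does not depend on $N$, and conditional expectations given $x$ can be approximated in $L^1(\mu)$ by continuous functions.

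The points $z$ and $z_1$ are distinct, lie in one $W_r$-orbit, and both have law $\nu$. So no conull set meets each $W_r$-orbit at most once, and Lemma 4.4 gives $h_\nu(a)>0$. By Corollary 3.2, there is a special set $Y$ with
$$\nu(Y)>0.\tag{5.2}$$
Fix $Y$, its field $k'$ and its families $\mathcal M(\cdot)$.

**Lemma 5.2.** *On almost every plaque, any three points $x_0,x_1,x_2$ in the support of the conditional measure, with distinct values of $\varphi$, satisfy*
$$\frac{\varphi(x_2)-\varphi(x_0)}{\varphi(x_1)-\varphi(x_0)}\in k'.$$

*Proof.* Let $\mathcal M^-(y)$ be the set of $V\in\mathcal M(y)$ such that $Va^j$ is reduced for all $j\ge0$. The map $V\mapsto Va$ injects $\mathcal M^-(y)$ into $\mathcal M^-(a^{-1}y)$. These sets have at most $N_0$ elements and $\nu$ is $a$-invariant, so the map is almost surely a bijection. Hence, for $\nu$-almost every $y$, each $V\in\mathcal M^-(y)$ has $Va^j$ reduced for all $j\in\mathbb Z$. By Lemma 4.2(b), such a $V$ is diagonal.

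Suppose $z\in Y$, and choose a diagonal member $V=\bigoplus_j k'\lambda_je_j$ of $\mathcal M(z)$. Then $V(1+s_mE_{i1})^{-1}$ lies in $\mathcal M^-(z_m)$. By property 2, it is almost surely diagonal. Thus $e_i+s_me_1\in\widehat V$, which means that $s_m\in k'\lambda_1/\lambda_i$. So $s_2/s_1\in k'$ almost surely on the event $z\in Y$.

By property 1 and the ergodicity of $\mu$, the function $\mathbb P(z\in Y\mid x)$ is the constant $\nu(Y)$. Property 3 now gives
$$0=\mathbb P(z\in Y,\ s_2/s_1\notin k')=\nu(Y)\,\mathbb P(s_2/s_1\notin k').$$
So the assertion holds for almost every triple. It extends to the support because $k'$ is closed. ∎

### 5.4. The special set has mass zero

The idea is that a $b$-orbit can begin a long stay near $Y$ only if $\varphi$ lies in one of a bounded number of very small balls. We first show that if three well separated points share a long stay, then that stay began earlier.

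**Lemma 5.3.** *The following holds for all sufficiently large integers $L$. Let $x\in\Omega$, $n\ge0$ and $V\in\mathcal M(c^nx)$. Let $u_0=1,u_1,u_2\in U_r$, with $\beta(u_m)=0$ in Case II. Put $s_m=\varphi(u_m)$ and $\tilde u_m=c^nu_mc^{-n}$. Assume that:*

- *the $s_m$ have mutual distances at least $q^{-L/10}$, and $s_2/s_1\in k'$;*
- *$V$ and the three forms $V\tilde u_m^{-1}b^{-L}$ are reduced.*

*Then $Vb$ is reduced, and in Case I we have $n\ge1$.*

*Proof.* Let $j$ be the index different from $1$ and $i$. Apply Lemma 4.2(a) to $V\tilde u_m^{-1}$ and $b^L$, and multiply rows $i$ and $j$ of the resulting matrix by $\tilde u_m$. With $p_m=e_i+s_me_1$, we obtain rows $v_m,v_m'\in\widehat V$ and scalars $y_m\in\mathcal O$ such that
$$\|v_m-p_m\|\le q^{-L},\qquad\|v_m'-e_j-y_mp_m\|\le\varepsilon.$$
By (5.1), we can take $\varepsilon=q^{-L}$ in Case II and $\varepsilon=\max(q^{-L},q^{-r-3n})$ in Case I. For large $L$, Lemma 4.3 gives $v\in\widehat V$ with $\|v-e_1\|\le q^{-L/2}$.

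In Case I, let $w\in\mathrm{GL}_3(\mathcal O)$ have rows $v,v_0',v_0$. Put $l=\lfloor L/6\rfloor$ and $d=\operatorname{diag}(t^{2l},t^{-l},t^{-l})$. Then $dwd^{-1}\in\mathrm{GL}_3(\mathcal O)$, so $\mathcal M(dc^nx)$ has a reduced member by (4.1). The lattice $dc^nx$ contains $t^{n-l}\mathbf e$. For large $L$, Lemma 4.1 therefore gives
$$n\ge l-c_0\ge L/9\ge1.$$
Thus $\varepsilon\le q^{-L/3}$ in both cases.

The cross product
$$(v_0'\times v_0)\times(v_1'\times v_1)$$
is within $\varepsilon$ of $\pm s_1e_j$, so it is nonzero. It spans the intersection of two planes, each spanned by vectors of $V$. Hence it lies in $\widehat V$. It follows that $e_j$ is within $\varepsilon q^{L/10}\le q^{-L/5}$ of $\widehat V$.

We have found a matrix within $q^{-L/5}$ of the identity whose rows lie in $\widehat V$. For large $L$, (4.1) with $d=b^{-1}$ shows that $Vb$ is reduced. ∎

For $n\ge0$, let $B(n,L)$ be the set of $x\in\Omega$ for which some $V\in\mathcal M(c^nx)$ satisfies both of these conditions:

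- $V$ and $Vb^{-L}$ are reduced;
- either $Vb$ is not reduced, or Case I holds and $n=0$.

Fix a typical plaque and a point $x_*$ in the support of its conditional measure. Suppose $x=ux_*$ lies in that support and in $B(n,L)$, with witness $V$. Then $Vc^nuc^{-n}$ is a reduced member of $\mathcal M(c^nx_*)$. Group these points $x$ into at most $N_0$ classes according to that member.

For large $L$, Lemmas 5.2 and 5.3 show that no class contains three points whose $\varphi$-values have mutual distances at least $q^{-L/10}$. So all the $\varphi$-values are covered by $2N_0$ balls of radius $q^{-L/10}$.

Put $j(L)=\lfloor L/30\rfloor$ and $\tau=\frac12\int f\,d\mu$. For large $L$, Lemma 5.1 gives, uniformly in $n$,
$$\mu\{x\in B(n,L):F_{j(L)}(x)\ge\tau j(L)\}\le2N_0\ell\,e^{-\tau j(L)/\ell}.\tag{5.3}$$

For $M\ge1$, define
$$O_M=\{z\in X:\ V\text{ and }Vb^{-M}\text{ are reduced for some }V\in\mathcal M(z)\}.$$
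This set is open and contains $Y$. Suppose that $x\in\Omega$ and $c^nx\in O_M$, with witness $V$. Let $m\ge0$ be the largest integer such that $V,Vb,\dots,Vb^m$ are all reduced, subject in Case I to $m\le n$.

This integer is finite in Case II as well. Otherwise Lemma 4.2(b) and (4.1) would show that $Vb^{3l}c^l$ is reduced for every $l\ge1$. This form belongs to $\mathcal M(c^{n-l}a^{-3l}x)$, and that lattice contains $t^{2(n-l)}\mathbf e$. For large $l$, this contradicts Lemma 4.1.

Put $(\kappa,n')=(2,n-m)$ in Case I and $(\kappa,n')=(1,n)$ in Case II. Then $b^{-m}c^nx=c^{n'}a^{-\kappa m}x$, and the witness $Vb^m$ shows that
$$a^{-\kappa m}x\in B(n',m+M).\tag{5.4}$$

Let $\Omega_M$ be the set of $x\in\Omega$ such that
$$F_{j(m+M)}(a^{-\kappa m}x)\ge\tau j(m+M)\qquad\text{for all }m\ge0.$$
Apply Birkhoff's theorem to $a$ and $a^{-1}$. For almost every $x$, the sum of $f(a^lx)$ over an integer interval $I\subset[-2L,2L]$ is $|I|\int f\,d\mu+o(L)$, uniformly in $I$. Taking $L=m+M$ shows that $\mu(\Omega_M)\to1$ as $M\to\infty$.

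By (5.3), (5.4) and the invariance of $\mu$, for large $M$ and all $n\ge0$,
$$\mu\{x:c^nx\in O_M\}\le\mu(\Omega\setminus\Omega_M)+2N_0\ell\sum_{L\ge M}e^{-\tau j(L)/\ell}.$$
The right side does not depend on $n$, and it tends to $0$ as $M\to\infty$. Since $O_M$ is open, the same bound holds for $\nu(O_M)$. Hence $\nu(Y)=0$, contradicting (5.2).

So every $E_\delta$ has upper box dimension zero. The set of exceptions is the countable union of the $R^2$-translates of the sets $E_{1/m}$. This proves Theorem 1. ∎

## 6. Proof of Theorem 3

Theorem 2 gives the lower bound. For the upper bound, fix $Z=X(\delta_0)$ and put $Z_\infty=\{x:Ax\subset Z\}$. It suffices to show that this compact set has upper box dimension at most $4$.

**Entropy on a special set.** Let $Y=\mathcal G(V)\Gamma/\Gamma$ be special, with field $k'$. Then $[k:k']\ge3$. Otherwise the first coordinate, as a $k'$-linear map $V\to k$, would have a kernel. Some lattice in $Y$ would then contain a nonzero vector with a zero coordinate, and its orbit would be unbounded.

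Represent the points of $Y$ by matrices $g$ in a compact subset of $\mathcal G(V)$. If $w\in G_r$ and $|w_{il}|\le q^{-r-3m}$ for $l\ne i$, then $a_i^jwa_i^{-j}\in G_r$ for $0\le j\le m$. So the itinerary of $g\Gamma\in Y\cap Z_\infty$ under $a_i$ up to time $m$ is determined by two data: the coset $G_rg$, and the line through the $i$-th row of $g$, known to precision a constant times $q^{-3m}$.

That line lies in a copy of $\mathbb P^2(k')$, which is covered by $O(q^{6m/[k:k']})$ balls of this radius. By Lemma 4.4, every $a_i$-invariant probability measure on $Y\cap Z_\infty$ has entropy at most $2\log q$.

**Entropy on $Z_\infty$.** By Proposition 3.1, the same bound holds for every $A$-invariant probability measure on $Z_\infty$. Given an $a_i$-invariant probability measure on $Z_\infty$, average it over a Følner sequence in $A$ and pass to a limit. Averaging preserves the entropy of $a_i$. This entropy is upper semicontinuous, because by Lemma 4.4 it is computed by one clopen partition. So the bound holds for all $a_i$-invariant measures.

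By the variational principle, $Z_\infty$ has at most $q^{2m+o(m)}$ itineraries up to time $m$ under each $a_i$.

**Covering $Z_\infty$.** Divide $Z_\infty$ into at most $q^{6m+o(m)}$ classes according to the three itineraries under $a_1,a_2,a_3$. If $x$ and $gx$ lie in one class, with $g\in G_r$, then (4.2) shows that every off-diagonal entry of $g$ has absolute value at most $q^{-3m}$. Two diagonal entries remain free, so each class is covered by $O(q^{6m})$ balls of radius $q^{-3m}$.

Thus $q^{12m+o(m)}$ balls of radius $q^{-3m}$ cover $Z_\infty$, and its upper box dimension is at most $4$. ∎
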